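\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\Ho}{\mathrm H}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Existence and Uniqueness of the $D0$--$D4$ Bound State\\ for any Number of Branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

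\begin{document}
\maketitle

\begin{abstract}
We determine the number of normalizable ground states of the quantum mechanical reduction of six dimensional supersymmetric gauge theory, for every compact connected gauge group and every representation of massless hypermultiplets. It is the dimension of one equivariant cohomology group of a cone defined by a cubic polynomial. In particular, $k$ $D0$--branes and $N$ coincident $D4$--branes have exactly one bound state at threshold for all $k,N\ge1$. For the model with sixteen supercharges we obtain, for every semisimple gauge group, the number predicted by Kac and Smilga.
\end{abstract}

\section{Introduction}

Reducing a supersymmetric gauge theory to $0+1$ dimensions gives a Schr\"odinger operator
\[
H=-\Delta+V+H_F
\]
on gauge invariant, vector valued functions. Here $V\ge0$ is a quartic polynomial and $H_F$ is a matrix which depends linearly on the coordinates. Such operators describe $D$--branes at low energy, and string dualities predict the dimension of their $L^2$ kernel \cite{W96,BFSS,DKPS}. The potential vanishes on an unbounded cone, along which the bosonic and fermionic zero point energies cancel. A ground state therefore sits at the edge of the continuous spectrum, and Fredholm theory does not apply.

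The system of $k$ $D0$--branes and $N$ coincident $D4$--branes has gauge group $\mathrm U(k)$, one adjoint hypermultiplet and $N$ fundamental ones \cite{DKPS,BD}. It is expected to have exactly one normalizable ground state once the free center of mass is removed. See \cite{Tong} for the conjecture in the language of instantons, \cite{KKKLL} for evidence from index computations, and \cite{LY} for the reasons why such indices need not count $L^2$ states.

For $k=N=1$, Sethi and Stern argued that the $L^2$ index is one \cite{SS97}, which gives uniqueness by their invariance theorem \cite{SS00}. Porrati and Rozenberg \cite{PR} proposed a deformation argument for existence, and Erd\H os, Hasler and Solovej \cite{EHS} turned it into a complete proof. We know of no proof for other values of $k$ and $N$. Without $D4$--branes one has the $\mathrm{SU}(k)$ model with sixteen supercharges. Its index was computed for $k=2$ in \cite{Yi,SS98}, and a recent preprint of OpenAI \cite{OAI} proves that the kernel is one dimensional for all $k$. For other gauge groups Kac and Smilga \cite{KS} obtained a count under the hypothesis that certain states remain normalizable when a mass is sent to zero.

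We compute $\dim\ker H$ for all gauge groups and all massless matter at once. The result contains the $D0$--$D4$ conjecture for all $k,N$ and the formula of Kac and Smilga. The count in \cite{OAI} is a special case, and we do not use it. Masses, which separate the $D4$--branes, and Fayet--Iliopoulos terms are not considered.

As in \cite{W82,PR,EHS}, we conjugate a complex supercharge by an exponential. As in \cite{OAI}, we compare $H$ with a confining operator by means of a gap for the fermionic states. That paper uses the plane wave deformation \cite{BMN}, most of whose ground states break up into clusters in the limit, and it analyzes the clusters on all scales. We keep the plane wave masses of the vector multiplet but reverse the sign for the hypermultiplets. Then, in one sector of angular momentum, no ground state can escape. To prove this we derive a Hardy inequality for fermionic states, with a constant independent of the model, from an identity of Sethi and Stern \cite{SS00}. That identity was modeled on work of Hitchin \cite{Hit}, and related identities give spectral bounds in K\"ahler geometry \cite{Gro}. Along the valleys we need only the leading harmonic approximation. The deformed problem is topological, and we solve it with arguments familiar from cohomological Donaldson--Thomas theory \cite{KoSo,Dav}.

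Section 2 defines the model. Section 3 states the theorems and reduces them to five propositions, which are proved in Section 4. Appendix A contains the spinor algebra and Appendix B the geometry of the valleys.

\section{The model}

Let $G$ be a compact connected Lie group, with an invariant scalar product on its Lie algebra $\g$. Let $M$ be a Euclidean space with orthogonal complex structures $I_1,I_2,I_3=I_1I_2$ and an orthogonal action of $G$ which commutes with them. We put $n=\frac12\dim_\R M$. The moment maps $\mu_i:M\to\g$ are defined by $\la\mu_i(q),A\ra=\frac12\la I_iAq,q\ra$. They satisfy
\begin{equation}\label{mom}
\la I_iAq,A'q\ra=\la\mu_i(q),[A,A']\ra ,\qquad A,A'\in\g .
\end{equation}
The configuration space is $X=\g^5\oplus M$. Its points are $\xi=(x^1,\dots,x^5,q)$, and $r=|\xi|$. We write $p_j=-i\partial_j$ for the momenta in an orthonormal basis $e_j$ of $X$. Repeated indices are summed.

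On $S=\R^8$ we fix symmetric matrices $\gamma^1,\dots,\gamma^5$ and antisymmetric matrices $s_1,s_2,s_3$ with
\[
\{\gamma^\alpha,\gamma^\beta\}=2\delta^{\alpha\beta},\quad \gamma^1\cdots\gamma^5=-1,\quad s_i^2=-1,\quad s_2s_1=s_3,\quad[\gamma^\alpha,s_i]=0 ,
\]
see \cite[Appendix A]{EHS}. Let $M\odot S$ be the quotient of $M\otimes S$ by the relations $I_iq\odot\ep=q\odot s_i\ep$, with the scalar product
\[
\la q\odot\ep,q'\odot\ep'\ra=\la q,q'\ra\la\ep,\ep'\ra+\la I_iq,q'\ra\la\ep,s_i\ep'\ra .
\]
The fermions are labeled by $E=(\g\otimes S)\oplus(M\odot S)$. They are self adjoint operators $c(e)$, $e\in E$, with $c(e)^2=|e|^2$, acting irreducibly on a complex space $\FF$. For an antisymmetric map $B$ of $E$ we set
\[
\widehat B=-\frac i4\sum_ec(e)c(Be),
\]
where $e$ runs through an orthonormal basis. The lowest eigenvalue of $\widehat B$ is $-\frac14\tr|B|$.

The supercharge associated with $\ep\in S$ is
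\[
Q_\ep=c(\sigma_\ep e_j)p_j+c(F_\ep(\xi)),
\]
where
\begin{align*}
\sigma_\ep\xi&=x^\alpha\otimes\gamma^\alpha\ep+q\odot\ep ,\\
F_\ep(\xi)&=-\sum_{\alpha<\beta}[x^\alpha,x^\beta]\otimes\gamma^\alpha\gamma^\beta\ep-\mu_i(q)\otimes s_i\ep+x^\alpha q\odot\gamma^\alpha\ep .
\end{align*}
A subscript $a$ refers to an orthonormal basis of $S$, and $\av=\frac18\sum_a$ is the average over this basis. On $\HH_0=L^2(X;\FF)$ the Hamiltonian is
\[
H=\av Q_a^2=-\Delta+V+2\widehat{B_\xi}.
\]
Here $V=|\Theta|^2$, where $\Theta(\xi)$ is the list of all $[x^\alpha,x^\beta]$ with $\alpha<\beta$, all $\mu_i(q)$ and all $x^\alpha q$, and
\[
B_\xi=\begin{pmatrix}-\operatorname{ad}x^\alpha\otimes\gamma^\alpha&-\mathsf R^T\\ \mathsf R&x^\alpha\odot\gamma^\alpha\end{pmatrix},\qquad \mathsf R(A\otimes\ep)=Aq\odot\ep .
\]
We abbreviate $\|Q\Psi\|^2=\av\|Q_a\Psi\|^2$ and $\|rQ\Psi\|^2=\av\|rQ_a\Psi\|^2$.

The physical Hilbert space $\HH\subset\HH_0$ is the common kernel of the gauge generators $(A\xi)\cdot p+\widehat A$, $A\in\g$. On $\HH$ one has $Q_\ep^2=|\ep|^2H$ (Appendix A). The $Q_\ep$ are essentially self adjoint on smooth functions of compact support, because their principal part is elliptic with constant coefficients. We define $H$ on $\HH$ as the square of $Q_\ep$ for any unit $\ep$. The symbol $\ker H$ always means the kernel in $\HH$.

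The group $\mathit{Spin}(5)$ acts on $\HH_0$ and on $\HH$ and commutes with $H$. For $b\in\mathfrak{so}(5)$ with spinor lift $b'$, the generator is $T(b)=(bx)\cdot p+\widehat{b'}$. We write $T_{\alpha\beta}$ when $b$ turns the $\alpha$ axis toward the $\beta$ axis, so that $b'=-\frac12\gamma^\alpha\gamma^\beta$. A state is called \emph{even} or \emph{odd} according to the action of the central element $-1\in\mathit{Spin}(5)$. The supercharges exchange even and odd states.

The \emph{$D0$--$D4$ model} has $G=\mathrm U(k)$ and, as a complex representation with respect to $I_1$,
\[
M=\mathfrak{sl}_k(\C)\oplus\mathfrak{sl}_k(\C)\oplus\operatorname{Hom}(\C^N,\C^k)\oplus\operatorname{Hom}(\C^k,\C^N).
\]
The trace of the adjoint hypermultiplet describes free motion along the $D4$--branes and has been omitted. For $k=N=1$ this is the model of \cite{EHS}. The choice $M=\g\otimes\mathbb H=\g_\C\oplus\g_\C$ gives the model with sixteen supercharges.

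\section{Results and outline of the proof}

\begin{theorem}\label{t1}
For all $k,N\ge1$ the $D0$--$D4$ model satisfies $\dim\ker H=1$.
\end{theorem}

To state the general result, we split $\xi$ into $\eta=(x^1,x^2,x^3,q)\in Y=\g^3\oplus M$ and $\varphi=x^4+ix^5\in\g_\C$. We set
\[
W(\eta)=\sum_{i=1}^3\la x^i,\mu_i(q)\ra-\la x^1,[x^2,x^3]\ra,\qquad\CC=\{W\ge0\}\subset Y,\qquad d=\dim G+n .
\]
Let $\Ho^*_{G,c}(\CC)=\Ho^*_G(\CC,\CC\setminus\{0\})$ be the compactly supported equivariant cohomology of this cone. All cohomology has complex coefficients.

We regard $M$ as a complex space by means of $I_1$, so that $G_\C$ acts on it. Given a character $\zeta$ of $G_\C$, a point is \emph{semistable} if some polynomial which transforms by a positive power of $\zeta$ does not vanish there. We mark sets of semistable points by the superscript $\sst$.

\begin{theorem}\label{t2}
For every $G$ and $M$,
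\[
\dim\ker H=\dim\Ho^d_{G,c}(\CC).
\]
This number has the following values.
\begin{itemize}
\item[(a)] Suppose that, for some character, all points of $\{\mu_2=\mu_3=0\}^{\sst}$ have finite stabilizer in $G_\C$. Then it is the middle Betti number of the quotient $\MM=\{\mu_2=\mu_3=0\}^{\sst}/G_\C$.
\item[(b)] If $G$ is semisimple and $M=\g\otimes\mathbb H$, it is the number of distinguished nilpotent orbits in $\g_\C$.
\item[(c)] If $M=0$ and $G$ is not trivial, it is zero.
\end{itemize}
\end{theorem}

\noindent{\bf Remark.} Part (a) covers all abelian theories and all framed quiver theories. A nilpotent element is distinguished if its centralizer in $\g_\C$ consists of nilpotent elements. Part (b) is the prediction of \cite{KS}. It gives $1$ for $\mathrm{SU}(k)$, and $2,4,3,6,11$ for $G_2,F_4,E_6,E_7,E_8$.

\medskip
Theorem \ref{t1} follows from (a). For the determinant character, $\mathrm{GL}_k(\C)$ acts freely on the semistable solutions of the ADHM equation $\mu_2=\mu_3=0$. The product $\C^2\times\MM$ is the moduli space of framed torsion free sheaves of rank $N$ and second Chern class $k$ on $\mathbb P^2$ \cite[Ch.~2]{Nak}. Hence $\dim_\C\MM=2Nk-2$. By scaling, $\MM$ has the homology of its central fiber over the affine quotient. This fiber is the punctual Quot scheme, which is projective and irreducible of dimension $Nk-1$ \cite{EL}. So the middle Betti number is one.

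\medskip
The proof of Theorem \ref{t2} rests on two estimates for the undeformed model.

\begin{proposition}\label{p1}
Let $\kappa=\frac{\sqrt5}2-1$. Every odd $\Phi\in C_0^\infty(X;\FF)$ satisfies $\|Q\Phi\|\ge\kappa\|\Phi/r\|$. Every even Schwartz function $\Psi\in\HH$ satisfies, for $|\ep|=1$,
\[
\dist(\Psi,\ker H)\le\kappa^{-1}\|rQ_\ep\Psi\| .
\]
\end{proposition}

Let $\PP$ be the real span of the cubic polynomials $\la x^\alpha,\mu_i(q)\ra$ and $\la x^\alpha,[x^\beta,x^{\beta'}]\ra$. These are the unbounded terms of indefinite sign which a quadratic deformation produces. The second estimate says that they are negligible at low energy.

\begin{proposition}\label{p2}
For $P\in\PP$ and $\delta>0$ there is a constant $C$ such that
\[
|\la\Psi,P\Psi\ra|\le\delta\|\Psi\|^2+C\|Q\Psi\|^2
\]
for all Schwartz functions $\Psi\in\HH_0$.
\end{proposition}

We now define the deformation. Put $\Gamma=\gamma^4\gamma^5$. Let $\ep_0$ be a unit vector fixed by the three commuting involutions $s_1\gamma^2\gamma^3$, $s_2\gamma^3\gamma^1$, $\gamma^4$. It exists because all their nontrivial products are traceless. Let $\ep_1=\Gamma\ep_0$. For $m\ge0$ we set
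\[
f=\tfrac12|\varphi|^2-|\eta|^2,\qquad Q^m_\ep=Q_\ep-m\,c(\sigma_{\Gamma\ep}\nabla f),\qquad D_m=\tfrac12(Q^m_{\ep_1}+iQ^m_{\ep_0}).
\]
Then $D_m=e^{-mf}D_0e^{mf}$. On $\HH$ we have $D_m^2=0$, and we put
\[
H_m=\{D_m,D_m^\dagger\}=(Q^m_{\ep_1})^2 .
\]
For $l\in\mathbb Z$ let $\HH^l$ be the subspace of $\HH$ on which $2T_{45}=l$. Its elements have the parity of $l$. The operator $D_m$ raises $l$ by one, and $H_m$ preserves $l$.

\begin{proposition}\label{p3}
Let $m>0$. On each $\HH^l$ the operator $H_m$ has discrete spectrum and Schwartz eigenfunctions, and its kernel is isomorphic to $\Ho^{d+l}_{G,c}(\CC)$.
\end{proposition}

The reason is that $D_m$ is a Witten deformation of an equivariant de Rham differential on $Y$.

\begin{proposition}\label{p4}
Fix $l\le0$. For small $m>0$, the kernel of $H_m$ in $\HH^l$ is zero if $l<0$, and has the same dimension as $\ker H$ if $l=0$.
\end{proposition}

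The proof uses a virial identity: on zero modes, $T_{45}$ agrees asymptotically with the positive quantity $m(|\varphi|^2+|q|^2)$. The signs in $f$ were chosen for this purpose. Zero modes with $l=0$ therefore live in the region $r\ll m^{-1/2}$, and Proposition \ref{p1} shows that they are close to $\ker H$.

Propositions \ref{p3} and \ref{p4} give the formula in Theorem \ref{t2}. They also give, for every model,
\begin{equation}\label{van}
\Ho^j_{G,c}(\CC)=0\qquad\text{for }j<d .
\end{equation}
We use (\ref{van}) for smaller gauge groups to prove the remaining assertions.

\begin{proposition}\label{p5}
In the cases (a), (b), (c) of Theorem \ref{t2}, the space $\Ho^d_{G,c}(\CC)$ has the dimension stated there.
\end{proposition}

\section{Proofs}

\subsection{Proof of Proposition \ref{p1}}

For $b\in\mathfrak{so}(5)$ put $v^b_\ep=\sigma_\ep(bx,0)+q\odot b'\ep$. The identity of Sethi and Stern \cite{SS00}, whose constants are checked in Appendix A, reads
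\begin{equation}\label{rot}
\av\{Q_a,c(v^b_a)\}=2T(b).
\end{equation}
Note that $\av|v^b_a|^2=|bx|^2-\frac18\tr(b'^2)|q|^2$.

\begin{lemma}\label{l1}
Let $\Psi\in\HH_0$ be a Schwartz function in the isotypic component of $\mathit{Spin}(5)$ with highest weight $(j_1,j_2)$, and let $J=j_1+j_2$. Then
\[
J\|\Psi\|^2\le\|Q\Psi\|\,\|r\Psi\|,\qquad J\|\Psi\|\le\|rQ\Psi\| .
\]
If $\Psi$ is odd, the first inequality also holds with $\sqrt5/2$ in place of $J$.
\end{lemma}

\begin{proof}
Each inequality is equivalent to the positivity of a family of invariant quadratic forms. For the first one these are $t\|Q\Psi\|^2+t^{-1}\|r\Psi\|^2-2J\|\Psi\|^2$, $t>0$. By Schur's lemma we may therefore assume that $\Psi$ is a highest weight vector, so that $(T_{12}+T_{45})\Psi=J\Psi$. Then (\ref{rot}) gives
\[
J\|\Psi\|^2\le\int\big(\av|Q_a\Psi|^2\big)^{1/2}\big(|x|^2-|x^3|^2+\tfrac12|q|^2\big)^{1/2}|\Psi| .
\]
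This implies both inequalities.

An odd representation has $J\ge2$ unless it is the spinor representation $\mathbf 4$, for which $J=1$. The traceless part of the tensor $\la x^\alpha,x^\beta\ra$ transforms in the representation $\mathbf{14}$, which does not occur in $\mathbf4\otimes\mathbf4=\mathbf1\oplus\mathbf5\oplus\mathbf{10}$. In the spinor case we thus have $\la\Psi,|x^3|^2\Psi\ra=\frac15\la\Psi,|x|^2\Psi\ra$. The integral above is then at most $\sqrt{4/5}\,\|Q\Psi\|\,\|r\Psi\|$.
\end{proof}

Every nontrivial representation has $J\ge1$. Applying the second inequality to radial cutoffs of a ground state, we recover the theorem of \cite{SS00} that ground states are $\mathit{Spin}(5)$ invariant. In particular $\ker H\subset\HH^0$.

Let $\Phi$ be odd. Since $\dim X\ge4$, we may assume that $\Phi$ vanishes near the origin. Define $g_t\ge0$ by
\[
g_t^2=\mathrm{const}\cdot(tr^2)^\kappa e^{-tr^2},\qquad\int_0^\infty g_t^2\,\frac{dt}t=1 .
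\]
Then $|\nabla g_t|^2=(\kappa-tr^2)^2g_t^2/r^2$. By Lemma \ref{l1},
\[
\|Qg_t\Phi\|^2\ge\sqrt5\,t\|g_t\Phi\|^2-t^2\|rg_t\Phi\|^2 .
\]
With respect to $g_t^2\,dt/t$, the variable $s=tr^2$ has mean $\kappa$ and variance $\kappa$. Hence $\sqrt5s-s^2-(\kappa-s)^2$ has mean $\sqrt5\kappa-\kappa^2-2\kappa=\kappa^2$. The IMS localization formula gives
\[
\|Q\Phi\|^2=\int_0^\infty\Big(\|Qg_t\Phi\|^2-\big\||\nabla g_t|\Phi\big\|^2\Big)\frac{dt}t\ge\kappa^2\|\Phi/r\|^2 .
\]

The vectors $Q_\ep\Phi$, with $\Phi\in\HH\cap C_0^\infty$ odd, are dense in the even part of $(\ker H)^\perp$. For such $\Phi$,
\[
|\la\Psi,Q_\ep\Phi\ra|\le\|rQ_\ep\Psi\|\,\|\Phi/r\|\le\kappa^{-1}\|rQ_\ep\Psi\|\,\|Q_\ep\Phi\| .
\]
This proves the second assertion. \qed

\subsection{Proof of Proposition \ref{p2}}

We work in $\HH_0$, so no gauge fixing is needed, and we may take $\Psi\in C_0^\infty$. We fix $\delta$ and the coefficients of $P$. These define a polynomial $P$ in every model. We prove the estimate with $4\delta$ in place of $\delta$, by induction on $\dim X$.

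Suppose that $M^G\ne0$, or that a nonzero element of $\g$ acts trivially on $X$. Then $H$ is the sum of a free Laplacian and the Hamiltonian of a smaller model, and $P$ does not depend on the free variables. In this case we are done. Otherwise Appendix B(i) assigns to each zero $\xi\ne0$ of $V$ a strictly smaller model. Up to isomorphism only finitely many models arise in this way. Let $C_1$ be a constant for which the proposition holds, with the given $\delta$, in all of them.

\medskip
\noindent{\it Step 1.} We claim that for each $L$ there is an $R$ such that
\begin{equation}\label{loc}
|\la\Psi,P\Psi\ra|\le2\delta\|\Psi\|^2+(C_1+1)\|Q\Psi\|^2
\end{equation}
whenever $\Psi$ is supported in a ball of radius $L$ contained in $\{r>R\}$.

Suppose that (\ref{loc}) fails for normalized $\Psi_\nu$ supported in balls which tend to infinity. We pass to subsequences freely. Put $E_\nu=\|Q\Psi_\nu\|^2$ and $\rho_\nu=(1+E_\nu)^{1/4}$.

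Each component of $\Theta$ has the form $\av\{Q_a,c(v_a)\}$ with $v_a$ constant. Indeed, one takes $v_\ep$ to be a multiple of $A\otimes\gamma^\alpha\gamma^\beta\ep$, $A\otimes s_i\ep$ or $q'\odot\gamma^\alpha\ep$. Hence $|\la\Psi_\nu,\Theta\Psi_\nu\ra|\le CE_\nu^{1/2}$. Since $\Theta$ is quadratic, its value at the mean position $\bar\xi_\nu=\la\Psi_\nu,\xi\Psi_\nu\ra$ differs from this expectation by $O(L^2)$. So $V(\bar\xi_\nu/\rho_\nu)$ is bounded. By Appendix B(ii) and scaling, there are zeros $\xi_\nu$ of $V$ such that $z=\xi-\xi_\nu$ is $O(\rho_\nu)$ on the support of $\Psi_\nu$, and such that the lowest transverse frequency $\omega_\nu=\omega(\xi_\nu)$ tends to infinity.

We expand around $\xi_\nu$, in the notation of Appendix B(i):
\[
Q_a=Q_a^{\rm lin}+c(F_a(z)),\qquad P(\xi_\nu+z)=P^{(2)}(z)+P(z).
\]
The first formula and (\ref{lin}) give
\begin{equation}\label{en}
\la\Psi_\nu,(p_s^2+p_g^2+H_f)\Psi_\nu\ra=O(\rho_\nu^4).
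\end{equation}
By (\ref{quad}), $\la\Psi_\nu,P^{(2)}\Psi_\nu\ra=o(\rho_\nu^4)$. Moreover $P(z)=O(\rho_\nu^3)$. If $E_\nu\to\infty$, it follows that $\la\Psi_\nu,P\Psi_\nu\ra=o(E_\nu)$, a contradiction.

So we may assume that $E_\nu$ converges. Then $z$ is bounded, $\xi_\nu\ne0$, and $\la\Psi_\nu,P^{(2)}\Psi_\nu\ra\to0$. We may also assume that the smaller models at the points $\xi_\nu$ are all the same, and we identify the spaces of the variables $z_s$ and $z_g$ for different $\nu$. Let $\Pi$ be the projection onto the ground state of $H_f$. By (\ref{en}),
\[
\|(1-\Pi)\Psi_\nu\|\to0,\qquad\|z_f\Psi_\nu\|\to0 .
\]
We view $\Phi_\nu=\Pi\Psi_\nu$ as a function of $(z_s,z_g)$ with values in the fermion space of the smaller model. These functions have uniformly bounded supports and gradients bounded in $L^2$. So they converge in $L^2$ to some $\Phi$ of norm one. By (\ref{slow}),
\[
\la\Psi_\nu,P\Psi_\nu\ra\to\la\Phi,P(z_s)\Phi\ra .
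\]

Let $Q^s_a$ be the supercharges of the smaller model, acting on $z_s$. We compute $\Pi Q_a\Psi_\nu$ term by term. First, $\Pi Q^f_a=0$. Next, $\Pi c(e)\Pi=0$ for $e\perp E_\xi$, by parity. Hence the term containing $p_g$ involves only $(1-\Pi)\Psi_\nu$, and it tends to zero as a distribution. Finally, in $\Pi c(F_a(z))\Psi_\nu$ we may replace $z$ by $z_s+z_g$ and $\Psi_\nu$ by $\Pi\Psi_\nu$, with an error $o(1)$ in $L^2$. Then only the $E_\xi$ component of $F_a$ contributes, and it is given by (\ref{slow}).

Thus $\Pi Q_a\Psi_\nu\to Q_a^s\Phi$ as distributions, and $\|Q^s\Phi\|^2\le\lim E_\nu$. The induction hypothesis, applied for fixed $z_g$, gives $|\la\Phi,P(z_s)\Phi\ra|\le\delta+C_1\lim E_\nu$. This contradiction proves (\ref{loc}).

\medskip
\noindent{\it Step 2.} Take a quadratic partition of unity subordinate to balls of radius $L$. Its localization error is $O(L^{-2})$, while $C_1$ does not depend on $L$. For large $L$ we obtain, for all $\Psi$,
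\begin{equation}\label{glob}
|\la\Psi,P\Psi\ra|\le3\delta\|\Psi\|^2+(C_1+1)\|Q\Psi\|^2+C_2\int_{r\le R+2L}|\Psi|^2 .
\end{equation}
In particular $P$ is form bounded by $H+1$.

\medskip
\noindent{\it Step 3.} Suppose there are normalized $\Psi_\nu$ with $|\la\Psi_\nu,P\Psi_\nu\ra|>4\delta+\nu E_\nu$, where again $E_\nu=\|Q\Psi_\nu\|^2$. By (\ref{glob}), $E_\nu\to0$. The number of dyadic shells between the radii $E_\nu^{-1/8}$ and $E_\nu^{-1/4}$ tends to infinity. Choose one of them, $R_\nu<r<2R_\nu$, in which the mass of $\Psi_\nu$ tends to zero. A radial quadratic partition of unity across this shell splits $\Psi_\nu$ into an inner part $\Psi_\nu'$ and an outer part. By (\ref{glob}), the outer part contributes at most $3\delta+o(1)$ to $|\la\Psi_\nu,P\Psi_\nu\ra|$.

The inner part satisfies $\|Q\Psi'_\nu\|=o(1/R_\nu)$ and $\|r\Psi'_\nu\|\le2R_\nu$. By Lemma \ref{l1}, its component orthogonal to the $\mathit{Spin}(5)$ invariants tends to zero in the form norm of $H+1$. The expectation of $P$ in an invariant state is zero, because $\PP$ contains only the representations $\mathbf5$ and $\mathbf{10}$. Hence $\la\Psi'_\nu,P\Psi'_\nu\ra\to0$, which is a contradiction. \qed

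\subsection{Proof of Proposition \ref{p3}}

Put $U=-W-m|\eta|^2$. In Appendix A(iii) we identify $\FF$ with the exterior algebra generated by the differentials of the coordinates on $Y$ and by further odd variables $\chi_A$, $A=1,\dots,\dim G$. The gauge group acts in the natural way, and
\begin{gather}
D_m=\mathrm d+\mathrm dU\wedge{}+i\,\iota_{\varphi\eta}+\chi_A\Big(2\frac\partial{\partial\bar\varphi_A}+m\varphi_A\Big)+[x^4,x^5]_A\,\chi_A^\dagger ,\label{D}\\
2T_{45}=N_Y-N_\chi+2\ell-d .\label{deg}
\end{gather}
Here $\mathrm d$ is the exterior derivative on $Y$, and $\iota_{\varphi\eta}$ is contraction with the complex vector field $\eta\mapsto\varphi\eta$. The operators $N_Y$ and $N_\chi$ are the two exterior degrees, and $\ell=x^4\cdot p^5-x^5\cdot p^4$.

\medskip
\noindent{\it Step 1: discreteness.} We claim that
\begin{equation}\label{grad}
|\nabla U|\ge m|\eta|\qquad\text{for large }|\eta| .
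\end{equation}
Where this fails we have $|\nabla W|\le3m|\eta|$ and $3W=\eta\cdot\nabla W\le-m|\eta|^2$. At the unit vector $\eta/|\eta|$ this means $|\nabla W|\le3m/|\eta|$ and $|W|\ge m/(3|\eta|)$. But $W$ vanishes at the zeros of $\nabla W$. Near those on the unit sphere, the \L ojasiewicz inequality gives $|W|^\theta\le C|\nabla W|$ with some $\theta<1$. This bounds $|\eta|$ and proves (\ref{grad}).

By Appendix A(iv), on $\HH^l$ the operator $H_m$ is the sum of $-\Delta$, a scalar potential $V_m\ge|\nabla U|^2+m^2|\varphi|^2$, and a matrix polynomial of degree at most one. Since $V_m\ge m^2r^2-C$, its resolvent is compact. Polynomially weighted $L^2$ estimates and elliptic regularity show that the eigenfunctions are Schwartz functions and that the reduced resolvent preserves the Schwartz space. By the Hodge decomposition, $\ker H_m$ is therefore the cohomology of $D_m$ on gauge invariant Schwartz functions, in each degree $l$.

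\medskip
\noindent{\it Step 2: reduction to the Cartan complex.} Consider the invariant states without any $\chi_A$ which have the form $e^{-m|\varphi|^2/2}$ times a holomorphic polynomial in $\varphi$ with values in the Schwartz forms on $Y$. By (\ref{D}) they form a subcomplex. We claim that it has the same cohomology as the full complex.

Filter both complexes by $l-N_\chi$. The filtration is finite in each degree. The associated graded differential is $\chi_A(2\partial/\partial\bar\varphi_A+m\varphi_A)$, which does not act on $Y$. By (\ref{deg}), only finitely many values of $\ell$ occur in each degree. For fixed $\ell$, the Laplacian of this differential is a harmonic oscillator in $\varphi$ plus a constant matrix. Its kernel consists of the homogeneous holomorphic polynomials times $e^{-m|\varphi|^2/2}$, with $N_\chi=0$. Its Green operator preserves Schwartz functions and commutes with $G$. So the inclusion induces an isomorphism on the cohomology of the graded complexes, which proves the claim.

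Now multiply by $e^{U+m|\varphi|^2/2}$ and rescale $\varphi$. The subcomplex becomes the Cartan complex \cite{GS} of $(\mathcal A,\mathrm d)$, where $\mathcal A$ is the space of all $e^U\psi$ with $\psi$ a Schwartz form on $Y$. By (\ref{deg}), $\HH^l$ corresponds to the Cartan degree $d+l$.

\medskip
\noindent{\it Step 3: the cohomology of $\mathcal A$.} Choose $R\ge1$ such that (\ref{grad}) holds for $|\eta|\ge R$. Choose an invariant vector field $\Xi$ with $\Xi U\le0$ which equals $-\nabla U/|\nabla U|^2$ for $|\eta|\ge R$. It is bounded, and all its derivatives are $O(1/|\eta|)$. Let $\Xi_t$ be its flow, and put
\[
h\alpha=-\int_0^\infty\Xi_t^*\,\iota_\Xi\alpha\,dt .
\]
Along a piece of trajectory in $\{|\eta|\ge R\}$ the function $U$ decreases at unit rate. Since $|U|\le C|\eta|^3$ there, we have $\int_0^t|\Xi_s\eta|^{-1}ds\le Ct^{2/3}$. By Gronwall's lemma, each derivative of $\Xi_t$ is then $O(e^{Ct^{2/3}})$, uniformly in $\eta$. The weight $e^U$ supplies a factor $e^{-t}$, and $|\eta|\le|\Xi_t\eta|+Ct$. Hence, wherever only such pieces of trajectories contribute, $h$ preserves the estimates which define $\mathcal A$, and $\mathrm dh+h\mathrm d=1$.

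Take $U_0>1+\max_{|\eta|\le R}|U|$ and put $Y_0=\{U\le-U_0\}$. Let $R'$ be a large regular value of $|\eta|$ on $\partial Y_0$. Let $Y_1$ be obtained from $\{U\le U_0\}$ by removing the tube
\[
\{\Xi_{-t}\eta:\ \eta\in\partial Y_0,\ |\eta|>R',\ 0<t\le2U_0\}.
\]
The sets $Y_0\subset Y_1$ are closed, $G$ invariant and invariant under the forward flow. The closure of $Y_1\setminus Y_0$ is a compact manifold with corners which contains the ball $|\eta|\le R$. Moreover $Y_1$ is a deformation retract of $Y$.

The operator $h$ contracts the complex of those forms in $\mathcal A$ which vanish on $Y_1$. It also contracts the complex of restrictions of $\mathcal A$ to $Y_0$: the form $h\alpha$ is defined on $\{U\le1-U_0\}$ and can be cut off by a function of $U$. Since $h$ commutes with $G$, the two corresponding Cartan complexes are acyclic, as one sees by filtering by polynomial degree. The remaining subquotient of $\mathcal A$ consists of the smooth forms on $Y_1$ which vanish on $Y_0$. By the equivariant de Rham theorem, its Cartan complex computes $\Ho^*_G(Y_1,Y_0)=\Ho^*_G(Y,Y_0)$.

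Finally, $Y_0=\{W+m|\eta|^2\ge U_0\}$ meets the ray through a unit vector $\eta$ if and only if $W(\eta)\ge-(4m^3/27U_0)^{1/2}$. The intersection is an interval whose inner end depends continuously on $\eta$. So $Y_0$ is homotopy equivalent to this set of unit vectors. For large $U_0$ that set retracts onto the set of unit vectors in $\CC$, because $W$ is a polynomial. As $Y$ and $\CC$ are contractible, $\Ho^*_G(Y,Y_0)\cong\Ho^*_G(\CC,\CC\setminus\{0\})$. \qed

\subsection{Proof of Proposition \ref{p4}}

We use the following identities from Appendix A(iv). On $\HH$ there are $P_1,P_2\in\PP$ with
\begin{equation}\label{Hm}
H_m=\av(Q^m_a)^2+mP_1=H+m^2|\nabla f|^2-2mT_{45}+3m\widehat\Gamma+mP_2 .
\end{equation}
Furthermore, writing $v^{\alpha\beta}$ for the field $v^b$ which belongs to $T_{\alpha\beta}$,
\begin{align}
\av\{Q^m_a,c(v^{12}_a)\}&=2T_{12},\label{v12}\\
\av\{Q^m_a,c(v^{45}_a)\}&=2T_{45}-2m(|\varphi|^2+|q|^2).\label{v45}
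\end{align}
We write $\|Q^m\Psi\|^2=\av\|Q^m_a\Psi\|^2$. Note that $r\le|\nabla f|\le2r$. For fixed $l$ and small $m$, (\ref{Hm}) and Proposition \ref{p2} give
\begin{equation}\label{apr}
H+m^2r^2\le C(H_m+m)\qquad\text{on }\HH^l .
\end{equation}
Suppose that $m\to0$ along a sequence and that $\Psi=\Psi_m\in\HH^l$ are normalized eigenfunctions of $H_m$ with eigenvalues $o(m)$. By (\ref{apr}), $\|Q\Psi\|\to0$. So $\la\Psi,P_1\Psi\ra\to0$ by Proposition \ref{p2}. With (\ref{Hm}) and (\ref{apr}) we obtain
\begin{equation}\label{small}
\|Q^m\Psi\|^2=o(m),\qquad\|r\Psi\|^2=O(1/m).
\end{equation}

\medskip
\noindent{\it Step 1: a gap.} Let $l=\pm1$ in the above. Then $\Psi$ is odd, so the eigenvalues of $T_{12}$ which occur in it have modulus at least $\frac12$. Both $\av(Q_a^m)^2$ and $r$ commute with $T_{12}$. We apply (\ref{v12}) to each eigencomponent of $\Psi$ and sum. This gives $\frac12\le\|Q^m\Psi\|\,\|r\Psi\|$, which contradicts (\ref{small}). Hence there is a $c_0>0$ with $H_m\ge c_0m$ on $\HH^{\pm1}$ for small $m$.

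The operator $Q^m_{\ep_1}$ maps an eigenfunction in $\HH^0$ with nonzero eigenvalue to one in $\HH^{-1}\oplus\HH^1$. So $H_m$ has no spectrum in $(0,c_0m)$ on $\HH^0$.

\medskip
\noindent{\it Step 2: the upper bound on $\dim\ker H$.} Let $g$ be a radial cutoff which equals one for $mr^2\le1$ and zero for $mr^2\ge4$, with $|\nabla g|^2\le Cm$. For $\Psi\in\ker H\subset\HH^0$ we have $g\Psi\to\Psi$ as $m\to0$, and
\[
\|Q^m_{\ep_1}g\Psi\|^2\le Cm\int\min(1,mr^2)|\Psi|^2=o(m).
\]
This is uniform on the unit sphere of any finite dimensional subspace of $\ker H$. By Step 1 and the min--max principle, the dimension of such a subspace is at most $\dim(\ker H_m\cap\HH^0)$ for small $m$. The latter number is finite and independent of $m$, by Proposition \ref{p3}. It therefore bounds $\dim\ker H$.

\medskip
\noindent{\it Step 3: concentration of the zero modes.} Let $l\le0$, let $m\to0$, and let $\Psi\in\ker H_m\cap\HH^l$ be normalized. We denote expectations in $\Psi$ by $\la\,\cdot\,\ra$. By (\ref{v45}) and (\ref{small}),
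\[
\frac l2-m\big\la|\varphi|^2+|q|^2\big\ra\to0 .
\]
This is impossible for $l<0$, which proves the first assertion. For $l=0$ it shows that $m\la|\varphi|^2+|q|^2\ra\to0$. It remains to control $x^1,x^2,x^3$.

For a radial function $g$ we have $\|Q^m_{\ep_1}g\Psi\|^2=\la|\nabla g|^2\ra$. We insert $g\Psi$ into (\ref{apr}), first with $g=r$ and then with $g=r^2$. This gives
\[
\|rQ\Psi\|\le C,\qquad\la(mr^2)^3\ra\le C .
\]
The eigenvalues of $T_{i4}$ in the representation $(j_1,j_2)$ have modulus at most $j_1$. So $\|T_{i4}\Psi\|\le\|rQ\Psi\|\le C$ by Lemma \ref{l1}. For $i=1,2,3$ the commutator of $T_{i4}$ with the function $\la x^i,x^4\ra$ is $|x^i|^2-|x^4|^2$, up to a phase. Hence
\[
m\big|\big\la|x^i|^2-|x^4|^2\big\ra\big|\le2m\|T_{i4}\Psi\|\,\big\|r|\varphi|\Psi\big\|\le C\la m|\varphi|^2\ra^{1/4}\la(mr^2)^3\ra^{1/4}\to0 .
\]
Thus $\la mr^2\ra\to0$. Since the third moment is bounded, also $\la(mr^2)^2\ra\to0$.

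Now $Q_{\ep_1}\Psi=m\,c(\sigma_{\Gamma\ep_1}\nabla f)\Psi$, and Proposition \ref{p1} yields
\[
\dist(\Psi,\ker H)\le2\kappa^{-1}m\|r^2\Psi\|\to0 .
\]
So for small $m$ no nonzero element of $\ker H_m\cap\HH^0$ is orthogonal to $\ker H$. This gives the inequality opposite to that of Step 2. \qed

\subsection{Proof of Proposition \ref{p5}}

We begin with two facts about local cohomology. Let $Z$ be a unitary representation of a compact connected group $L$, let $w$ be an invariant holomorphic polynomial, and put $Z_\ge=\{\operatorname{Re}w\ge0\}$. For an invariant locally closed set $\Sigma\subset w^{-1}(0)$ we write
\[
h^j_L(\Sigma;Z)=\Ho^j_{L,\Sigma}(Z_\ge)
\]
for the equivariant cohomology of $Z_\ge$ with supports in $\Sigma$. A closed subset of $\Sigma$ and its complement give a long exact sequence.

Near a point with $w=0$ and $\mathrm dw\ne0$, the pair $(Z_\ge,w^{-1}(0))$ is the product of a ball with a closed half plane and one of its boundary points. Its local cohomology vanishes. Therefore
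\begin{equation}\label{crit}
h^j_L(\Sigma;Z)=h^j_L(\Sigma\cap\{\mathrm dw=0\};Z).
\end{equation}
The second fact is a case of hyperbolic localization \cite{Bra}. We include a proof.

\begin{lemma}\label{l2}
Let $\beta$ be a central cocharacter of $L$. Let $Z=Z^0\oplus Z^+\oplus Z^-$ be the decomposition by the sign of its weights, and let $\Sigma\subset Z^0$. Then
\[
h^j_L(\Sigma\times Z^+;Z)\cong h_L^{j-\dim_\R Z^-}(\Sigma;Z^0).
\]
\end{lemma}

\begin{proof}
By invariance of $w$ we have $Z_\ge\cap\{z_+=0\}=Z^0_\ge\times Z^-$. By the Thom isomorphism, it suffices to show that restriction to this set does not change the cohomology with supports in $\Sigma\times Z^+$. Take local cohomology along $\{z_-=0\}$ and push it forward to $Z^0$. Restriction gives an equivariant morphism of complexes of sheaves on $Z^0$. It suffices to check that this is an isomorphism on ordinary cohomology over every closed ball $B\subset Z^0$.

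For $0\le\delta\le\infty$ put $A_\delta=Z_\ge\cap\{z_0\in B,\ |z_+|\le\delta\}$ and $A'_\delta=A_\delta\cap\{z_-\ne0\}$. The flow $\beta(e^{-t})$ preserves $w$ and $z_0$, contracts $z_+$ and expands $z_-$. It retracts $(A_\infty,A'_\infty)$ onto $(A_\delta,A'_\delta)$ for each $\delta>0$. It also retracts $A_\delta'$ onto $A_\delta\cap\{|z_-|\ge1\}$. By excision, for finite $\delta$ the pair $(A_\delta,A'_\delta)$ has the cohomology of the compact pair $(A_\delta\cap\{|z_-|\le1\},A_\delta\cap\{|z_-|=1\})$. Continuity of \v Cech cohomology allows us to pass to $\delta=0$.
\end{proof}

\noindent{\it Reduction to the null cone.} Let $Z=\g_\C\oplus M$, with points $(\Phi,q)$, where $\Phi=x^2-ix^3$. Then
\[
W=\la x^1,\mu_\R(\Phi,q)\ra+\operatorname{Re}w(\Phi,q).
\]
Here $\mu_\R=\mu_1-[x^2,x^3]$ is the moment map of $Z$, and $w$ is the invariant holomorphic cubic with $\operatorname{Re}w=\frac12\la I_2\Phi q,q\ra$. It is linear in $\Phi$, and its critical set is given by $\mu_2=\mu_3=0$, $\Phi q=0$.

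Over the set $\mu_\R\ne0$ the cone $\CC$ is a bundle of closed half spaces, which has no compactly supported cohomology. The rest of $\CC$ is $\g\times(Z_\ge\cap\mu_\R^{-1}(0))$. Let $\NN\subset Z$ be the null cone, that is, the common zero set of the homogeneous invariant polynomials of positive degree. By Neeman's theorem \cite{Nee}, the gradient flow of $-|\mu_\R|^2$ defines an equivariant deformation retraction of $Z$ onto $\mu_\R^{-1}(0)$. It preserves the invariant polynomials, and the preimage of $0$ is $\NN$. Hence
\begin{equation}\label{null}
\Ho^{j+\dim G}_{G,c}(\CC)\cong h^j_G(\NN;Z).
\end{equation}
We must compute this space for $j=n$. By (\ref{van}) it vanishes for $j<n$.

Let $\LL$ be the set of $q$ in the null cone of $M$ with $\mu_2(q)=\mu_3(q)=0$. For an invariant open subset $\LL'\subset\LL$, contracting $\Phi$ to zero gives
\begin{equation}\label{red}
h^j_G(\g_\C\times\LL';Z)\cong\Ho^j_{G,\LL'}(M).
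\end{equation}

\medskip
\noindent{\it Case (c).} Here $n=0$ and $w=0$. The space $\Ho^0_{G,\NN}(\g_\C)$ is zero because $\NN\ne\g_\C$.

\medskip
\noindent{\it Case (a).} We first show, for every model and every character, that
\begin{equation}\label{ss}
h^j_G(\NN;Z)\cong h^j_G(\NN^{\sst};Z)\qquad\text{for }j\le n .
\end{equation}
We use induction on $\dim G$ and the following facts, due to Kempf, Hesselink, Kirwan and Ness; see \cite[\S\S12--13]{Kir} and, for linear actions with a character, \cite[\S2]{Hos}.

The unstable set $Z\setminus Z^{\sst}$ has a finite filtration by closed sets whose successive differences are of the form
\[
\Sigma_\beta=G\times_L(Z^{0,\sst}\times Z^+).
\]
Here $\beta$ is a nontrivial cocharacter of $G$, the group $L$ is its centralizer, and $Z^0,Z^\pm$ are as in Lemma \ref{l2}. Semistability in $Z^0$ refers to a character of $L'=L/\beta(S^1)$. Furthermore, every unstable point of a representation is destabilized by a cocharacter whose parabolic subgroup contains the stabilizer of the point.

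We have $Z^0=\lf_\C\oplus M^0$. Put $n_L=\dim_\C M^0$. Since $M$ is self dual, $\dim_\R Z^-=\dim(G/L)+n-n_L$. On $Z^0$ the map $\mu_\R$ takes values in $\lf$, so by Neeman's theorem $\NN\cap Z^0$ is the null cone $\NN_L$ of $L$. Thus $\NN\cap\Sigma_\beta=G\times_L(\NN_L^{\sst}\times Z^+)$. The local cohomology complex along $\Sigma_\beta$ is $G$ equivariant. Restricting it to a fiber of $\Sigma_\beta\to G/L$ and taking supports in that fiber therefore differ by the shift $\dim(G/L)$. With Lemma \ref{l2} we obtain
\[
h^j_G(\NN\cap\Sigma_\beta;Z)\cong h_L^{j+\dim(G/L)}(\NN_L^{\sst}\times Z^+;Z)\cong h_L^{j-n+n_L}(\NN_L^{\sst};Z^0).
\]

Now $Z^0=\C\times Z'$, where $\C$ is the line of $\beta$ in $\lf_\C$ and $Z'$ belongs to the model $(L',M^0)$. The function $w$ does not depend on the first factor, and $\NN_L=\{0\}\times\NN'$. By (\ref{van}) and the induction hypothesis, $h^i_{L'}(\NN'^{\,\sst};Z')=0$ for $i<n_L$. The same then holds for $L$, by the spectral sequence with fiber $BS^1$. The factor $\{0\}\subset\C$ raises degrees by two. So $h^j_G(\NN\cap\Sigma_\beta;Z)=0$ for $j\le n+1$, and the long exact sequences give (\ref{ss}).

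Now assume the hypothesis of (a), and let $(\Phi,q)\in Z^{\sst}$ be a critical point of $w$. If $q$ were unstable, it would be destabilized by a cocharacter whose parabolic subalgebra contains $\Phi$, since $\Phi q=0$. This cocharacter would also destabilize $(\Phi,q)$. So $q$ is semistable, and $\Phi=0$ because the stabilizer of $q$ is finite. Thus $\NN^{\sst}$ and $\g_\C\times\LL^{\sst}$ contain the same critical points. By (\ref{crit}), (\ref{red}) and (\ref{ss}),
\[
h^n_G(\NN;Z)\cong\Ho^n_{G,\LL^{\sst}}(M).
\]
By the hypothesis on stabilizers, $\{\mu_2=\mu_3=0\}^{\sst}$ is smooth of complex codimension $\dim G$, and $\MM$ is an orbifold of complex dimension $e=n-2\dim G$. The set $\MM_0=\LL^{\sst}/G_\C$ is the central fiber of the projective morphism from $\MM$ to the affine quotient. It is compact, and by scaling it has the same homology as $\MM$. The Thom isomorphism and Poincar\'e duality give
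\[
\Ho^n_{G,\LL^{\sst}}(M)\cong\Ho^e_{\MM_0}(\MM)\cong\Ho_e(\MM_0)\cong\Ho_e(\MM).
\]

\medskip
\noindent{\it Case (b).} Here $n=2\dim G$, and $\LL$ is the variety of commuting pairs of nilpotent elements of $\g_\C$. We use Premet's theorem \cite{Pre}: for a complex semisimple Lie algebra, all irreducible components of this variety have the dimension of the Lie algebra, and they correspond bijectively to the distinguished nilpotent orbits. So $\LL$ has real codimension $n$. By (\ref{red}), the dimension of $h^n_G(\g_\C\times\LL;Z)$ is the number of these orbits.

Let $\mathit{Nil}\subset\g_\C$ be the nilpotent cone. The sets $\NN$ and $\mathit{Nil}\times\LL$ contain the same critical points of $w$, namely the commuting nilpotent triples. By (\ref{crit}) and the long exact sequence, it remains to show that
\[
h^j_G\big((\g_\C\setminus\mathit{Nil})\times\LL;Z\big)=0\qquad\text{for }j\le n .
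\]
By the Leray spectral sequence for the map $(\Phi,q)\mapsto[\Phi]\in\g_\C/\!/G_\C$, it suffices to prove this over small neighborhoods of the class of each semisimple $\Phi_0\ne0$.

After conjugation, the centralizer of $\Phi_0$ is $L_\C$, where $L$ is the centralizer of a nontrivial cocharacter $\beta$. Let $\mathcal O$ be the set of $\Phi\in\lf_\C$ for which all eigenvalues of $\operatorname{ad}(\Phi-\Phi_0)$ on $\g_\C$ have modulus less than a small number. The sets $G_\C\times_{L_\C}\mathcal O$ are the preimages of a fundamental system of neighborhoods of $[\Phi_0]$. So we must consider $h^j_L(\mathcal O\times\LL;\lf_\C\oplus M)$.

For $\Phi\in\mathcal O$ the equation $\Phi q=0$ forces $q\in M^0=\lf_\C\oplus\lf_\C$. By (\ref{crit}) we may therefore replace $\LL$ by $\LL_L\times M^+$, where $\LL_L=\LL\cap M^0$. We apply Lemma \ref{l2} and then contract $\mathcal O$ linearly to $\Phi_0$, which acts trivially on $M^0$. The result is
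\[
h^j_L(\mathcal O\times\LL;\lf_\C\oplus M)\cong\Ho^{j-n+n_L}_{L,\LL_L}(M^0),\qquad n_L=2\dim L .
\]
By Premet's theorem $\dim_\C\LL_L=\dim[\lf,\lf]<\dim L$. So $\LL_L$ has real codimension at least $n_L+2$ in $M^0$, and the group vanishes for $j\le n+1$. \qed

\section*{Appendix A}

The products of $1,\gamma^\alpha,\gamma^\alpha\gamma^\beta$ ($\alpha<\beta$) with $1,s_i$ form an orthogonal basis of the $8\times8$ matrices. All of them except the identity are traceless. The symmetric ones are $1$, $\gamma^\alpha$ and $\gamma^\alpha\gamma^\beta s_i$. Let $|\ep|=1$ and $\tau_\alpha=\la\ep,\gamma^\alpha\ep\ra$. The average of $\tau_\alpha$ over an orthonormal basis is zero. The vectors $\gamma^\alpha\ep,s_i\ep$ form an orthonormal basis of $S$. Expanding $\ep\ep^T$ in the basis of matrices, one finds
\begin{gather*}
\pi_\ep:=\ep\ep^T+s_i\ep\ep^Ts_i^T=\tfrac12(1+\tau_\alpha\gamma^\alpha),\\
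\sum_{\alpha\ne\beta}\gamma^\alpha\{\gamma^\beta,\ep\ep^T\}\gamma^\alpha=\tau_\beta-\gamma^\beta\qquad(\beta\text{ fixed}).
\end{gather*}
The map $\sigma_\ep$ is an isometry, and $\sigma_\ep\sigma_\ep^T=1\odot\pi_\ep$ on $M\odot S$. For a smooth map $v:X\to E$, put $L=\mathrm dv\circ\sigma_\ep^T$. The Clifford relations give
\begin{equation}\label{anti}
\{Q_\ep,c(v)\}=2(\sigma_\ep^Tv)\cdot p-i\tr L+2\,\widehat{L-L^T}+2\la F_\ep,v\ra .
\end{equation}
The trace of $L$ is the divergence of $\sigma_\ep^Tv$. It vanishes in all the cases below.

\medskip
\noindent{\bf (i)} {\it The supersymmetry algebra.} One has $\sigma_\ep^TF_\ep=A\xi$ with $A=\tau_\alpha x^\alpha$. Also $|F_\ep|^2=V$, since the mixed terms cancel by the Jacobi identity and (\ref{mom}). For $v=F_\ep$, the two spinor identities show that the diagonal blocks of $L-L^T$ are $\operatorname{ad}x^\alpha\otimes(\tau_\alpha-\gamma^\alpha)$ and $x^\alpha\odot(\tau_\alpha+\gamma^\alpha)$. The off diagonal part is $\mathsf R-\mathsf R^T$, because $\gamma^\alpha\ep,s_i\ep$ is an orthonormal basis. Hence
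\[
Q_\ep^2=-\Delta+V+2\widehat{B_\xi}+2\big((A\xi)\cdot p+\widehat A\big).
\]
The last term vanishes on $\HH$, and its average over a basis of spinors is zero.

\medskip
\noindent{\bf (ii)} {\it Rotations.} For $v=v^b_a$, tracelessness gives $\av\sigma_a^Tv_a^b=(bx,0)$ and $\av\la F_a,v_a^b\ra=0$. On $\g\otimes S$ the average of $L$ is $\frac18[b',\gamma^\alpha]\gamma^\alpha=\frac12b'$. On $M\odot S$ it is $b'\av\pi_a=\frac12b'$. So (\ref{anti}) gives (\ref{rot}).

\medskip
\noindent{\bf (iii)} {\it The complex supercharge.} We have $\gamma^1\gamma^2\gamma^3=\Gamma$. On the plane $S_0$ spanned by $\ep_0,\ep_1$ it follows that $s_i=-\gamma^i\Gamma$ for $i=1,2,3$. This plane is preserved by $\gamma^4$ and $\gamma^5$. For $\ep\in S_0$ we obtain
\begin{equation}\label{F}
F_\ep=\sigma_{\Gamma\ep}\nabla W+\sigma_{\gamma^4\ep}(x^4\eta)+\sigma_{\gamma^5\ep}(x^5\eta)-[x^4,x^5]\otimes\Gamma\ep .
\end{equation}
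The space $E$ is the orthogonal sum of $\sigma_{\ep_0}Y$, $\sigma_{\ep_1}Y$ and $\g\otimes S_0$.

Put $u=\ep_0-i\ep_1$ and extend all formulas complex linearly. Then $\Gamma u=iu$, $\gamma^4u=\bar u$, $\gamma^5u=i\bar u$ and $D_m=\frac i2Q^m_u$. For orthonormal bases $e_j$ of $Y$ and $t_A$ of $\g$, the operators
\[
\theta_j=\tfrac12c(\sigma_ue_j),\qquad\chi_A=\tfrac12c(t_A\otimes\bar u)
\]
form a complete set of fermionic creation operators. We identify $\theta_j$ with exterior multiplication by $\mathrm d\eta_j$. Inserting (\ref{F}) into $\frac i2Q^m_u$ gives (\ref{D}). Under $T_{45}=\ell-\frac12\widehat\Gamma$, the $\theta_j$ have charge $\frac12$ and the $\chi_A$ have charge $-\frac12$. Since $\widehat\Gamma$ is traceless and $\dim Y-\dim G=2d$, this gives (\ref{deg}).

\medskip
\noindent{\bf (iv)} {\it The deformed Hamiltonian.} With $v=\sigma_{\Gamma\ep}\nabla f$ we have
\[
(Q^m_\ep)^2=Q_\ep^2-m\{Q_\ep,c(v)\}+m^2|\nabla f|^2 .
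\]
We evaluate (\ref{anti}) for $\ep=\ep_1$ and for the average over a basis. The term $\la F_\ep,v\ra$ lies in $\PP$ for every $\ep$. In both cases the first order term is $2\ell$.

In both cases also $L-L^T=-2\Gamma$. Indeed, on $M\odot S$ we have $L-L^T=-2\{\Gamma,\pi_\ep\}$, where $\pi_{\ep_1}=\frac12(1-\gamma^4)$ and $\av\pi_a=\frac12$. On $\g\otimes S$ we have
\[
L-L^T=-\Big\{\Gamma,\ 2\sum_{\alpha\le3}\gamma^\alpha\ep\ep^T\gamma^\alpha+\sum_{\alpha=4,5}\gamma^\alpha\ep\ep^T\gamma^\alpha\Big\}.
\]
The second entry of the bracket has average $1$. For $\ep=\ep_1$, note that $\{\Gamma,\ep'\ep'^T\}$ is $\Gamma$ times the projection onto the span of $\ep'$ and $\Gamma\ep'$, for any unit $\ep'$. The vectors $\gamma^4\ep_1,\gamma^5\ep_1$ lie in $S_0$, and $S$ is the orthogonal sum of $S_0,\gamma^1S_0,\gamma^2S_0,\gamma^3S_0$. So the result is again $-2\Gamma$. This proves (\ref{Hm}).

On $\HH^l$ the operator $\ell$ is a constant matrix. The scalar potential of $H_m$ is $V_m=|F_{\ep_1}-m\sigma_{\Gamma\ep_1}\nabla f|^2$. By (\ref{F}) and the gauge invariance of $U$,
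\[
V_m=|\nabla U|^2+|x^4\eta|^2+|x^5\eta|^2+|[x^4,x^5]|^2+m^2|\varphi|^2 .
\]
Finally, $\av\la\sigma_{\Gamma\ep_a}\nabla f,v_a^{12}\ra=0$ and $\av\la\sigma_{\Gamma\ep_a}\nabla f,v_a^{45}\ra=|\varphi|^2+|q|^2$. Together with (\ref{rot}) this gives (\ref{v12}) and (\ref{v45}).

\section*{Appendix B}

\noindent{\bf (i)} {\it The harmonic approximation.} Let $V(\xi)=0$. Then the $x^\alpha$ commute, $x^\alpha q=0$ and $\mu_i(q)=0$. Define $\mathsf R_qA=Aq$ and $\mathsf R_\xi A=A\xi$ for $A\in\g$, and put $I_0=1$. We define nonnegative operators on $\g$, $M$ and $X$ by
\[
\Omega^2=\mathsf R_\xi^T\mathsf R_\xi,\qquad\Lambda_M^2=-x^\alpha x^\alpha+\sum_{i=0}^3I_i\mathsf R_q\mathsf R_q^TI_i^T,\qquad\Lambda=\Omega^{\oplus5}\oplus\Lambda_M .
\]
The operator $\Lambda_M$ commutes with the $I_i$. By (\ref{mom}), the four spaces $I_i\g q$ are orthogonal, and $\Lambda_M(I_iAq)=I_i(\Omega A)q$. On the complement of their sum, $\Lambda_M^2=-x^\alpha x^\alpha$. Let $\omega(\xi)$ be the least nonzero eigenvalue of $\Lambda$, with $\omega(\xi)=\infty$ if $\Lambda=0$.

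Let $K$ be the identity component of the stabilizer of $\xi$. Its Lie algebra is $\kk=\ker\Omega$. Put $M_\xi=\ker\Lambda_M$. The \emph{smaller model} at $\xi$ is $(K,M_\xi)$. Its configuration space is $X_\xi=\ker\Lambda$, and its fermions are labeled by $E_\xi=(\kk\otimes S)\oplus(M_\xi\odot S)$. We have $X_\xi=X$ only if $q\in M^G$ and the $x^\alpha$ act trivially on $X$. There are finitely many conjugacy classes of stabilizers, and $M$ has finitely many isomorphism types of subrepresentations for each of them. So only finitely many smaller models occur.

Let $\mathrm d\Theta$ and $\mathrm dF_a$ denote the derivatives at $\xi$. Expanding the squares gives
\[
|\mathrm d\Theta\,z|^2+|\mathsf R_\xi^Tz|^2=|\Lambda z|^2 ,
\]
where the terms which mix $\g^5$ and $M$ cancel because $x^\alpha q=0$. Also $\mathrm d\Theta$ vanishes on $\g\xi$. Hence $\ker\mathrm d\Theta=X_\xi\oplus\g\xi$. We write $z=z_s+z_g+z_f$, with $z_s\in X_\xi$, $z_g\in\g\xi$ and $z_f$ orthogonal to both. Then $|\mathrm d\Theta\,z|=|\Lambda z_f|$, and the frequencies of this potential add up to $4\tr\Omega+\tr\Lambda_M$.

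The diagonal and off diagonal parts of $B_\xi$ anticommute. This gives $|B_\xi|=(\Omega\otimes1)\oplus(\Lambda_M\odot1)$. So $\ker B_\xi=E_\xi$, and the lowest eigenvalue of $2\widehat{B_\xi}$ is $-4\tr\Omega-\tr\Lambda_M$. Consider
\[
H_f=p_f^2+|\Lambda z_f|^2+2\widehat{B_\xi},
\]
acting on $z_f$ and on the fermions in $E_\xi^\perp$. It has a unique ground state, of energy zero, and a gap of at least $2\omega(\xi)$. Let $Q_a^{\rm lin}=c(\sigma_ae_j)p_j+c(\mathrm dF_az)$, and let $Q_a^f$ be obtained from it by omitting the derivatives in $z_s$ and $z_g$. Both $\sigma_a(X_\xi^\perp)$ and the range of $\mathrm dF_a$ are orthogonal to $E_\xi$. The computation in Appendix A(i) gives
\begin{equation}\label{lin}
\av(Q_a^{\rm lin})^2=p_s^2+p_g^2+H_f,\qquad\av(Q_a^f)^2=H_f .
\end{equation}
In particular each $Q^f_a$ annihilates the ground state.

Let $P\in\PP$. Its gradient is a fixed linear function of $\Theta$. So $P(\xi+z)=P^{(2)}(z)+P(z)$, where $P^{(2)}(z)=\la z,\mathsf Pz\ra$ with a symmetric matrix $\mathsf P$ satisfying $|\mathsf Pz|\le C|\Lambda z_f|$. By operator monotonicity of the square root, $|P^{(2)}(z)|\le C\la z_f,\Lambda z_f\ra$. Hence $\pm P^{(2)}\le C(1+H_f/\omega(\xi))$.

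The ground state expectation of $P^{(2)}$ is $\frac12\tr(\mathsf P\Lambda^{-1})$, with the inverse taken on the range of $\Lambda$. This trace is zero. Indeed, $\Lambda$ is block diagonal, and the diagonal blocks of $\mathsf P$ on the five copies of $\g$ vanish. The block on $M$ is a combination of the maps $I_ix^\alpha$, and $I_ix^\alpha\Lambda_M^{-1}$ anticommutes with $I_j$ for $j\ne i$. For normalized $\Psi$ it follows that
\begin{equation}\label{quad}
|\la\Psi,P^{(2)}\Psi\ra|\le C(t+t^{1/2}),\qquad t=\la\Psi,H_f\Psi\ra/\omega(\xi),
\end{equation}
with $C$ independent of $\xi$.

We denote the polarizations of $F_a$ and $P$ by the same letters. Differentiating the identities which express gauge covariance, we find for $z\in\ker\mathrm d\Theta$ and $A\in\g$
\[
2F_a(z,A\xi)=-\mathrm dF_a(Az)\in E_\xi^\perp,\qquad P(z,z,A\xi)=-2P(\xi,z,Az)=0 .
\]
Let $F_a^s$ be the map $F_a$ of the smaller model. It is the $E_\xi$ component of the restriction of $F_a$ to $X_\xi$. Therefore
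\begin{equation}\label{slow}
F_a(z_s+z_g)-F_a^s(z_s)\in E_\xi^\perp,\qquad P(z_s+z_g)=P(z_s).
\end{equation}
The restriction of $P$ to $X_\xi$ is the polynomial $P$ of the smaller model.

\medskip
\noindent{\bf (ii)} {\it The choice of a base point.}

\begin{lemma}
Let $V(\xi_\nu)$ be bounded. Along a subsequence there are zeros $\xi'_\nu$ of $V$ such that $\xi'_\nu-\xi_\nu$ is bounded and $\omega(\xi'_\nu)\to\infty$.
\end{lemma}

\begin{proof}
We may pass to subsequences and move each $\xi_\nu$ by an element of $G$. We first claim the following, for any sequence in any orthogonal representation $X$ of a compact group. There is a closed connected subgroup $K$ such that $\dist(\xi_\nu,X^K)$ is bounded and
\begin{equation}\label{orb}
\inf\{|A\xi_\nu|:\ A\perp\kk,\ |A|=1\}\to\infty .
\end{equation}
We use induction on $\dim G$, and we may assume that $G$ is connected and $X^G=0$. If $\xi_\nu$ is bounded, take $K=G$. Otherwise let $|\xi_\nu|\to\infty$ and $\xi_\nu/|\xi_\nu|\to e$. The stabilizer $G_e$ has smaller dimension than $G$. By the slice theorem we may assume that $\xi_\nu\in(\g e)^\perp$. Let $K$ be given by the induction hypothesis for $G_e$ acting on $(\g e)^\perp$.

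Suppose that $A_\nu\perp\kk$ and that $A_\nu\xi_\nu$ is bounded. Write $A_\nu=A_\nu'+A_\nu''$ with $A'_\nu\in\g_e$ and $A''_\nu\perp\g_e$. The projection of $A_\nu\xi_\nu$ onto $\g e$ has norm at least a constant times $|\xi_\nu||A''_\nu|$. So $A''_\nu\to0$ and $A''_\nu\xi_\nu$ is bounded. Then $A'_\nu\xi_\nu$ is bounded, and $A'_\nu\to0$ by the choice of $K$. This proves (\ref{orb}).

We now make four bounded changes of $\xi_\nu=(x,q)$. None of them affects (\ref{orb}).

First, replace $\xi_\nu$ by its average over $K$. Since $\Theta$ is quadratic and the $K$ orbit has bounded diameter, $\Theta(\xi_\nu)$ stays bounded.

Second, the vectors $x^\alpha\xi_\nu$ consist of components of $\Theta$, so they are bounded. By (\ref{orb}), the component of $x^\alpha$ orthogonal to $\kk$ tends to zero. We delete it. Then $x^\alpha$ lies in the center of $\kk$, so $[x^\alpha,x^\beta]=0$ and $x^\alpha q=0$.

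Third, $\mu=(\mu_1,\mu_2,\mu_3)$ maps $M^K$ into $\mathfrak n^3$, where $\mathfrak n$ is the space of $K$ invariant elements of $\kk^\perp$. For $A\in\mathfrak n$ we have $|Aq|=|A\xi_\nu|$. The adjoint of $\mathrm d\mu$ at $q$ sends $(A_1,A_2,A_3)$ to $I_iA_iq$. By (\ref{mom}) and the boundedness of $\mu(q)$,
\[
|I_iA_iq|^2\ge\sum_i\big(|A_iq|^2-C|A_i|^2\big).
\]
By (\ref{orb}), the map $\mathrm d\mu:M^K\to\mathfrak n^3$ thus has a right inverse whose norm tends to zero. The second derivative of $\mu$ is constant. The contraction principle gives a zero of $\mu$ in $M^K$ at distance $o(1)$ from $q$. We replace $q$ by it. Now $V(\xi_\nu)=0$.

Fourth, consider the finitely many weights of the center of $\kk$ on $M$. We may assume that the value of each weight at $x$, a vector in $\R^5$, either stays bounded or tends to infinity. Project the $x^\alpha$ onto the common kernel of the weights of the first kind. This is a bounded change, and $V$ remains zero.

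Now the nonzero eigenvalues of $-x^\alpha x^\alpha$ on $M$ tend to infinity. By (\ref{orb}), so do those of $\Omega$. By the description of $\Lambda_M$ in (i), it follows that $\omega\to\infty$.
\end{proof}

\end{document}
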